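\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{JK}{Theorem (Jo--Kim)}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}

\title[The Markus conjecture for convex affine manifolds]
{A short proof of the Markus conjecture\\ for convex affine manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57N16, 53C15, 52A20}

\begin{document}

\begin{abstract}
Jo and Kim proved that a closed convex affine manifold with developing image
$\Omega\neq\R^n$ has no parallel volume, provided that the identity component
of $\Aut(\Omega)$ has a limit point on $\partial\Omega$, or that $n\le5$.
We give a short, self-contained proof which needs neither proviso. It shows
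that the holonomy of a closed affine manifold with parallel volume preserves
no nonempty proper convex subset of $\R^n$. In particular, the Markus
conjecture holds for convex affine manifolds of every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected affine $n$-manifold, and let $\Gamma=\pi_1(M)$
act on the universal cover $\tM$ by deck transformations. The affine structure
gives a holonomy homomorphism $\rho\colon\Gamma\to\Aff(\R^n)$ and a developing
map $D\colon\tM\to\R^n$. The map $D$ is a local diffeomorphism, and it is
\emph{$\rho$-equivariant}: $D(\gamma x)=\rho(\gamma)D(x)$. Its image
$\Omega=D(\tM)$ is open and $\rho$-invariant. Let $\lambda(\gamma)$ be the
linear part of $\rho(\gamma)$. We say that $M$ has \emph{parallel volume} if
$\det\lambda(\gamma)=1$ for all $\gamma$. The Markus conjecture \cite{Ma}
asserts that such a manifold is \emph{complete}, that is, $D$ is a
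diffeomorphism onto $\R^n$.

\subsection*{Previous results}
The conjecture is known for nilpotent holonomy \cite{FGH} and for linear
holonomy of discompacity at most one \cite{Ca}. For quotients of domains of
$\R^n$ it was recently proved when the holonomy is virtually solvable, or has
linear part in a semisimple group of real rank one \cite{DGH}.

For convex manifolds it was proved by Jo \cite{Jo} when $n\le4$, and by Jo and
Kim \cite{JK04} under a hypothesis on the projective automorphisms of $\Omega$.
The best result known to us is the following
\cite[Theorems 1.1 and 1.2]{JK}. In it, $\Aut^0(\Omega)$ is the identity
component of the group of affine automorphisms of $\Omega$, and
$\Lambda_{\Aut^0(\Omega)}$ is the set of points of $\partial\Omega$ at which
some $\Aut^0(\Omega)$-orbit in $\Omega$ accumulates.

\begin{JK}
Let $M$ be a closed convex affine manifold with $\Omega\ne\R^n$. If
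$\Lambda_{\Aut^0(\Omega)}\neq\emptyset$, or if $n\le 5$, then $M$ does not have
parallel volume.
\end{JK}

The account of the state of the art in \cite[\S1.1]{DGH}, from November 2026,
still records the convex case as known in dimensions at most five. We know of
no proof of the Jo--Kim theorem other than the original one. That proof uses
results of Benz\'ecri and Vey on convex domains, together with one-parameter
groups and horospheres, to show that a counterexample $\Omega$ would be
homogeneous. It then applies two theorems of Goldman and Hirsch \cite{GH86}:
homogeneous domains are semialgebraic, and the holonomy of a closed manifold
with parallel volume preserves no nonempty proper semialgebraic
set.\footnote{The second theorem comes from the transitivity of the Zariski
closure of $\rho(\Gamma)$. It is paraphrased in \cite[\S9.2]{Ba} as saying that
$\Omega$ lies in no proper semialgebraic set, with no mention of invariance.
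However, a half-space containing $\Omega$ need not be invariant, and a group
with transitive Zariski closure can preserve a proper convex domain, as the
affine deformations of surface groups in \cite{Me} do.}
The case $n\le5$ also needs a classification of the properly convex
quasi-homogeneous domains of dimension at most four into nineteen types.

\subsection*{What is new}
We give a direct proof which uses none of these results and yields a stronger
statement.

\begin{theorem}
Let $M$ be a closed connected affine $n$-manifold with parallel volume. Then
the only nonempty $\rho$-invariant convex subset of $\R^n$ is $\R^n$.
\end{theorem}

Applying this to the convex hull of $\Omega$ gives the following.

\begin{corollary}
The developing image $\Omega$ of a closed affine manifold with parallel volume
lies in no half-space. If $\Omega$ is convex, then $\Omega=\R^n$. In
particular, if $D$ is a diffeomorphism onto a convex domain, then $M$ is
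complete.
\end{corollary}

This contains the Jo--Kim theorem, with no hypothesis on the limit set or on
the dimension, and so settles the convex case left open in \cite{JK}.

The idea is as follows. Suppose that $\Omega\neq\R^n$ is convex. Apart from a
degenerate case, we can push $D$ equivariantly along straight lines until its
image is disjoint from $\Omega$. The fibres of this homotopy carry a
volume-preserving flow which enters $M\times[0,1]$ at the bottom and can never
leave. This is impossible, because $M\times[0,1]$ has finite volume.

\subsection*{Sources of the ideas}
Lemma~\ref{average} is a standard use of partitions of unity. Comparing $D$
with other equivariant maps by means of the parallel volume form is the idea
behind the radiance obstruction of Goldman and Hirsch \cite{GH84}, who used it
to exclude invariant affine subspaces. Lemma~\ref{flow} combines this idea
with following the fibres of a map, as in Hirsch's proof of the no-retraction
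theorem \cite{Hi}, and with Poincar\'e's recurrence argument. The recession
(or asymptotic) cone is a basic tool in \cite{Ve,Jo,JK}. Fried \cite{Fr}
showed, with no volume assumption, that $\Omega$ never lies between two
parallel hyperplanes, and that $M$ has Euler characteristic zero if $\Omega$
lies in a half-space. The first of these results could replace the centroid
argument in Case~1 below. None of the cited results is assumed in what
follows.

\section{Two lemmas}

\begin{lemma}\label{average}
Let $\sigma\colon\Gamma\to\Aff(\R^n)$ be a homomorphism and let
$K\subset\R^n$ be a nonempty $\sigma$-invariant convex set. Then there is a
smooth $\sigma$-equivariant map $\tM\to\R^n$ with values in $K$.
\end{lemma}

\begin{proof}
Since $M$ is compact, there is a smooth compactly supported function
$\chi\ge0$ on $\tM$ which is positive somewhere on each $\Gamma$-orbit. After
dividing $\chi$ by the locally finite sum $\sum_\gamma\chi(\gamma^{-1}x)$, we
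may assume that this sum equals $1$. Choose $p\in K$ and put
\[
 f(x)=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}x)\,\sigma(\gamma)p .
\]
This is a finite convex combination of points of $K$, so it lies in $K$. The
map $f$ is smooth, and it is equivariant because affine maps respect convex
combinations.
\end{proof}

The next lemma is the only place where parallel volume is used.

\begin{lemma}\label{flow}
Suppose that $M$ has parallel volume, and let $F\colon\tM\to\R^n$ be smooth and
$\rho$-equivariant. Then $\Omega$ is contained in the closure of $F(\tM)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ act on $\tM\times\R$ through the first factor, and consider the
$\rho$-equivariant map
\[
 \Phi=(\Phi_1,\dots,\Phi_n)\colon\tM\times\R\to\R^n,\qquad
 \Phi(x,t)=(1-t)D(x)+tF(x).
\]
Let $\omega=dy_1\wedge\dots\wedge dy_n$ be the standard volume form of $\R^n$.
Define a volume form $\mu$ and a vector field $Z$ on $\tM\times\R$ by
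\[
 \mu=dt\wedge D^*\omega,\qquad \iota_Z\mu=\Phi^*\omega .
\]
Since $\rho(\Gamma)$ preserves $\omega$, both $\mu$ and $Z$ descend to
$M\times\R$. We have:
\begin{enumerate}
\item[(a)] the local flow $\varphi_s$ of $Z$ preserves $\mu$;
\item[(b)] $\Phi$ is constant along the trajectories of $Z$ in $\tM\times\R$;
\item[(c)] $dt(Z)=1$ on the level $t=0$.
\end{enumerate}
Indeed, (a) holds because $\mathcal L_Z\mu=d\,\Phi^*\omega=0$. For every smooth
function $h$ we have
\[
 dh(Z)\,\mu=dh\wedge\iota_Z\mu=dh\wedge d\Phi_1\wedge\dots\wedge d\Phi_n .
\]
Taking $h=\Phi_i$ gives (b). Taking $h=t$ gives (c), since $\Phi(\cdot,0)=D$.

Suppose that the open set $U=\R^n\setminus\overline{F(\tM)}$ meets $\Omega$.
Then $D^{-1}(U)\times\{0\}$ projects to a nonempty open subset $V$ of
$M\times\{0\}$. Consider a forward trajectory starting in $V$. By (c), it enters
the region $t>0$ and never returns to $t=0$, since at a first return we would
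have $dt(Z)\le0$. By (b), it has a lift along which $\Phi$ is a constant
belonging to $U$. So it never reaches $t=1$, where $\Phi=F$. The trajectory
therefore stays in the compact set $M\times[0,1]$, and is defined for all
$s\ge0$. Put
\[
 B_k=\{\varphi_s(p): p\in V,\ k<s<k+1\}\subset M\times[0,1],
 \qquad k=0,1,2,\dots
\]
These sets are nonempty, and they are open because $Z$ is transverse to $V$.
Since $B_k=\varphi_k(B_0)$, by (a) they all have the same positive volume. They
are pairwise disjoint: if $\varphi_s(p)=\varphi_{s'}(p')$ with $p,p'\in V$ and
$s<s'$, then $\varphi_{s'-s}(p')=p$, which is a return to $t=0$. This
contradicts the finiteness of the volume of $M\times[0,1]$.
\end{proof}

\section{Proof of the theorem}

Lemma~\ref{average} with $\sigma=\rho$, followed by Lemma~\ref{flow}, shows that
\begin{equation}\label{contains}
 \text{every nonempty closed $\rho$-invariant convex set contains $\Omega$.}
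\end{equation}

Suppose that $C\ne\R^n$ is a nonempty $\rho$-invariant convex set. A proper
convex subset of $\R^n$ lies in a closed half-space, so we may replace $C$ by
its closure. Then $\Omega\subset C$ by \eqref{contains}. Consider the recession
cone
\[
 R=\{v\in\R^n: C+rv\subset C\text{ for all }r\ge0\}.
\]
It is a $\lambda$-invariant convex cone containing $0$. It has the familiar
property that
\begin{equation}\label{recession}
 \text{if $p_i\in C$, $|p_i|\to\infty$ and $p_i/|p_i|\to v$, then $v\in R$.}
\end{equation}
Indeed, for $q\in C$ and $r\ge0$, the points $q+\frac{r}{|p_i|}(p_i-q)$ lie in
$C$ for large $i$ and converge to $q+rv$. In particular, $R$ contains the
direction of every ray contained in $C$.

\medskip\noindent
\textbf{Case 1: $R=-R$.}
Then $R$ is a linear subspace and $C=R+(C\cap R^\perp)$. We have $R\ne\R^n$
because $C\neq\R^n$, and $C\cap R^\perp$ is bounded by \eqref{recession}. So
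the image of $C$ in $\R^n/R$ is compact and convex. It has nonempty interior
because $\Omega\subset C$. The induced affine action of $\Gamma$ on $\R^n/R$
preserves this image, and hence fixes its centroid. The preimage of the
centroid is a $\rho$-invariant proper affine subspace of $\R^n$. It cannot
contain the open set $\Omega$, and this contradicts \eqref{contains}.

\medskip\noindent
\textbf{Case 2: $R\neq-R$.}
Then $P=\{v\in R:-v\notin R\}$ is nonempty and $\lambda$-invariant. It is also
convex. Indeed, it is stable under positive scaling, and it is stable under
addition: if $v,w\in P$ and $-(v+w)\in R$, then $-v=-(v+w)+w\in R$, which is
false. Lemma~\ref{average} with $\sigma=\lambda$ gives a smooth
$\lambda$-equivariant map $X\colon\tM\to P$. For each $r\ge0$ the map
\[
 F_r=D-rX
\]
is then smooth and $\rho$-equivariant.

Fix $x\in\tM$. The ray $r\mapsto F_r(x)$ starts at $D(x)\in C$. It leaves $C$
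because $-X(x)\notin R$, and by convexity it never comes back. Thus the
$\Gamma$-invariant open sets $\{x\in\tM:F_r(x)\notin C\}$ increase with $r$ and
cover $\tM$. Since $M$ is compact, one of them is all of $\tM$. For this $r$,
the image of $F_r$ misses $C$, and hence misses the nonempty open set $\Omega$.
This contradicts Lemma~\ref{flow}. \qed

\begin{remarks}
(1) The theorem also holds if $\det\lambda(\gamma)=\pm1$ for all $\gamma$: pass
to the orientation cover.

(2) The volume hypothesis cannot be dropped, as the circle
$(0,\infty)/\langle y\mapsto2y\rangle$ shows.

(3) We did not assume that $D$ is injective or that $\rho(\Gamma)$ is discrete.
So the corollary contains the Jo--Kim theorem whether ``convex'' means that
$\Omega$ is convex, or that $D$ is a diffeomorphism onto a convex domain. We
make no claim of completeness for manifolds that are not convex in the second
sense.
\end{remarks}

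\end{document}
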